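# The equivariant string orientation of topological modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that genuine equivariant TMF has a string orientation for every compact Lie group. The orientation is $E_\infty$, natural in the group, and unique up to contractible choice. We also construct the twists of equivariant TMF by $H^4(BG;\mathbb Z)$ and show that $\mathrm{TMF}^G\simeq\mathrm{TMF}$ for simply connected $G$. No primes are inverted. As an application, the Euler classes and discrete torsion invariants of Berwick-Evans lift from modular forms to TMF.

## 1. Introduction

For a finite group $G$, Berwick-Evans [BE] studies three structures in equivariant elliptic cohomology over $\mathbb C$: twists by $H^4(BG;\mathbb Z)$, Euler classes of string representations, and gauging with discrete torsion. He expects the Euler classes and their gaugings to lift to TMF. This is a special case of two problems from Lurie's survey [Lu1, §5]: to construct degree-four twists of equivariant TMF ("2-equivariance"), and to construct an equivariant string orientation.

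### Previous results

- Nonequivariantly, the string orientation is due to Ando–Hopkins–Strickland [AHS] and Ando–Hopkins–Rezk [AHR].
- In characteristic zero, equivariant versions are due to Ando [A], Ando–Greenlees [AG] and Berwick-Evans–Tripathy [BET].
- Integral equivariant TMF was constructed by Gepner–Meier [GM] and Gepner–Linskens–Pol [GLP], following Lurie. See also [LMN].
- Lin and Yamashita have the integral orientation for a restricted class of groups, and conjecture it for all compact Lie groups [LY, Fact 2.84, Conjecture 2.85]. See also [LTY].
- Twists for tori are sketched in [GKMP], where a fuller account by Meier is announced.

### New results

We work with presheaves of spectra on the global orbit category; definitions are in §2. The presheaves $\mathbf{spin}$ and $\mathbf{string}$ classify virtual equivariant spin and string bundles of rank zero. The presheaf $\mathbf Z(4)$ classifies degree-four Borel cohomology classes, and $\mathbf{pic}$ classifies twists of equivariant TMF. There are maps
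$$\lambda=\tfrac{p_1}{2}:\mathbf{spin}\to\mathbf Z(4),\qquad \Theta:\mathbf{spin}\to\mathbf{pic},$$
where $\Theta$ is the equivariant $J$-homomorphism.

**Theorem A.**

1. There is a map $\tau:\mathbf Z(4)\to\mathbf{pic}$ with a homotopy $\tau\lambda\simeq\Theta$. The space of such pairs is contractible.
2. The restriction of $\Theta$ to $\mathbf{string}$ is null, and its space of nullhomotopies is contractible.
3. At the trivial group this nullhomotopy is an $E_\infty$ map $\sigma:\mathrm{MString}\to\mathrm{TMF}$. It refines the Witten genus and lifts to an $E_\infty$ map to $\mathrm{tmf}$.

**Corollary B.** Let $G$ be a compact Lie group. A string structure on a virtual $G$-representation $V$ of dimension $n$ determines an equivalence of $\mathrm{TMF}_G$-modules
$$\mathrm{TMF}_G\wedge S^V\simeq\Sigma^n\mathrm{TMF}_G.$$
For a spin $G$-bundle $V$ of rank $n$ on a $G$-space $X$, there is a twisted Thom isomorphism
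$$\widetilde{\mathrm{TMF}}{}_G^{\,*}(X^V)\cong\mathrm{TMF}_G^{*-n}\big(X;\tau(-\lambda V)\big).$$
These are natural in $G$ and $X$ and multiplicative in $V$. The Borel completion of a string Thom class is the Thom class given by $\sigma$.

This proves the conjecture of Lin and Yamashita, with $\sigma$ as the nonequivariant orientation. In [AHR] the orientation is specified by its genus, so $\sigma$ is such an orientation by A(3). We make no claim about other $E_\infty$ refinements of the Witten genus.

**Theorem C.** If $G$ is compact and simply connected, then $\mathrm{TMF}\to\mathrm{TMF}^G$ is an equivalence. Suppose also that $G$ is simple, with dual Coxeter number $h^\vee$ and positive generator $c\in H^4(BG;\mathbb Z)$. Then the $G$-equivariant cohomology of a point, twisted by $\tau(kc)$, has the following form.

- It vanishes for $-h^\vee<k<0$.
- For $k\ge0$ it is a locally free sheaf on the moduli stack of oriented elliptic curves. Its rank is the number of irreducible positive energy representations of $LG$ of level $k$.

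Applications to gauging and to vanishing of the Witten genus are in §7.

### Method

We call a presheaf *acyclic* if it has no maps to the units of equivariant elliptic cohomology. Trivializations over an acyclic presheaf are unique, so their coherence is automatic.

We first prove that $\mathbf{su}$ and $\mathbf{spin}$ are acyclic by identifying the relevant moduli with weighted projective stacks. Acyclic presheaves form a tensor ideal, and the complex analogue of $\mathbf{string}$ is close to a tensor product with $\mathbf{su}$. A rigidity lemma disposes of the difference.

The link between the orientation and Looijenga's theorem is due to Ando [A]. Powers of the augmentation ideal and the theorem of the cube are used as in [AHS]. The description of $SU(n)$-equivariant elliptic cohomology by projective space was announced by Gepner and Meier and is used in [LY].

## 2. Setup

### 2.1 Presheaves

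Let $\mathrm{Glo}$ be the global orbit $\infty$-category of objects $\mathbf BA$, with $A$ a compact abelian Lie group. Its mapping spaces are $\mathrm{Map}(\mathbf BA,\mathbf BA')=\mathrm{Hom}(A,A')\times BA'$. An *orbispace* is a functor from $\mathrm{Glo}^{op}$ to spaces. For any compact Lie group $G$, a $G$-space $X$ defines an orbispace $X/\!/G$, and $\mathbf BG=\mathrm{pt}/\!/G$. Put $P=\mathbf BU(1)$, with tautological character $L$.

A *presheaf* will mean a presheaf of connective spectra. Fibres are formed in connective spectra, and tensor products are pointwise. An ordinary spectrum or abelian group also denotes the constant presheaf.

For a spectrum $F$, put $F^b(A)=\tau_{\ge0}F^{BA_+}$. Let $\mathbf{ko}(A)$ and $\mathbf{ku}(A)$ be the group completions of the spaces of real and complex $A$-representations. Define
$$\mathbf Z(n)=(\Sigma^nH\mathbb Z)^b,\qquad \mathbf{su}=\mathrm{fib}\big(\mathbf{ku}\to(\tau_{\le2}ku)^b\big),$$
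$$\mathbf{spin}=\mathrm{fib}\big(\mathbf{ko}\to(\tau_{\le2}ko)^b\big),\qquad \mathbf{string}=\mathrm{fib}\big(\mathbf{ko}\to(\tau_{\le4}ko)^b\big).$$
Then $\Omega^\infty\mathbf Z(2)=P$ and $\mathbf{string}=\mathrm{fib}(\lambda)$. The composite of $\lambda$ with realification $\mathbf{su}\to\mathbf{spin}$ is $-c_2$.

We view $E_\infty$-monoids as functors on finite pointed sets, which gives:

$(*)$ For $E_\infty$-monoids $M,N$ in orbispaces, $\mathrm{Map}_{E_\infty}(M,N)$ is a limit of the spaces $\mathrm{Map}(M^k,N^l)$, indexed by the arrows $\langle k\rangle\to\langle l\rangle$.

### 2.2 Equivariant elliptic cohomology

A *chart* is an even periodic $E_\infty$-ring $R$ with an oriented elliptic curve $E$, such that $\mathrm{Spec}\,\pi_0R\to\mathcal M_{ell}$ is smooth. An affine open of $E$ is again a chart. Objects for TMF are defined as limits over étale charts. We fix a chart until §6.

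We use the following from [GM] and [GLP, Theorems A, B, D].

**(I1)** There is a product-preserving functor $\mathbf BA\mapsto E_A=\mathrm{Hom}(\widehat A,E)$ from $\mathrm{Glo}$ to flat proper spectral $R$-schemes.

**(I2)** A pointed finite $A$-complex $X$ has a reduced cohomology sheaf $\mathcal E_A(X)\in\mathrm{QCoh}(E_A)$, with $\mathcal E_A(A/A'_+)=\mathcal O_{E_{A'}}$. There are coherent Künneth and base-change maps. For a torus $T$, the Künneth maps of $\mathcal E_T$ and its base-change maps along all $A\to T$ are equivalences. Also $\mathcal E_{U(1)}(S^L)=\mathcal O_E(-0)$.

For an $E_\infty$-$R$-algebra $B$ and an orbispace $X$, put
$$\mathcal O_B(A)=B\otimes_R\Gamma(E_A,\mathcal O),\qquad\mathcal O_B(X)=\lim_{\mathbf BA\to X}\mathcal O_B(A).$$
The $R$-module $\Gamma(E_A,\mathcal O)$ is dualizable, and (I1) gives
$$\mathcal O_B(X\times\mathbf BA)=\mathcal O_{\mathcal O_B(A)}(X).\tag{1}$$

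### 2.3 Covers

Call $A$ *2-generated* if it is topologically generated by two elements. A *cover* is an inclusion of components $X'\subset X$ of orbispaces that is an equivalence at all 2-generated groups. The covers of representables form a Grothendieck topology. Sheafification does not change values at 2-generated groups, and in particular at tori.

**Lemma 2.1.** If $X\subset\mathbf BA$ is a cover and $\mathcal F\in\mathrm{QCoh}(E_A)$, then $\Gamma(E_A,\mathcal F)\simeq\lim_{\mathbf BA'\to X}\Gamma(E_{A'},\mathcal F)$.

*Proof.* We induct on closed subgroups. If $A$ is 2-generated there is nothing to prove.

Otherwise $A$ surjects onto some $(\mathbb Z/p)^3$. Let $V$ be the sum of the nontrivial characters of this quotient. Every homomorphism from $(\mathbb Z/p)^3$ to an elliptic curve over a field has a kernel. So the Euler class $\mathcal E(S^V)\to\mathcal O$ vanishes at every point of the affine scheme $E[p]^3$, and is nilpotent.

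Consequently, for any orbispace $Z$ over $\mathbf BA$, the projection $Z\times_{\mathbf BA}(S(\infty V)/\!/A)\to Z$ is an equivalence on $\mathcal F$-cohomology. This reduces the claim to its pullbacks to the cells of $S(\infty V)$. These have proper isotropy, so induction applies. ∎

Let $\mathcal Q$ be the sheafification of $A\mapsto\mathrm{Perf}(E_A)$, and let $\mathbf{pic}$ be its presheaf of Picard spectra. By Lemma 2.1, each $\mathcal O_B$ is a sheaf, $\mathrm{Perf}(E_A)\to\mathcal Q(A)$ is fully faithful, and
$$\Omega\,\mathbf{pic}=gl_1\mathcal O_R.$$
For $\mathcal N\in\mathcal Q(X)$, twisted cohomology is defined by the spectrum $\Gamma(X,\mathcal N)=\mathrm{map}(1,\mathcal N)$.

### 2.4 Thom sheaves

Call a real $A$-representation *toral* if it is pulled back from a torus. By (I2), $V\mapsto\Theta(V)=\mathcal E_A(S^V)^{-1}$ is a natural symmetric monoidal functor on toral representations. These are cofinal, since $V\oplus V$ is always toral. So $\Theta$ extends to the components of $\mathbf{ko}$ represented by differences of toral representations.

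By Borel [Bo], two commuting elements of a compact simply connected group lie in a maximal torus. Hence the toral components form a cover of $\mathbf{spin}$. By $(*)$, $\Theta$ extends uniquely to $\mathbf{spin}\to\mathbf{pic}$.

For a spin bundle $V$ on $X$, the reduced cohomology of the Thom space with coefficients in $\mathcal N$ is
$$\Gamma(X,\Theta(V)^{-1}\otimes\mathcal N).\tag{2}$$
This holds on a cover by the definition of $\Theta$, and hence on $X$.

The genuine spectra enter only through their defining property [GM, GLP, LY]:

**(I3)** For a $G$-space $X$ and a complex representation $V'$, we have $\mathrm{TMF}_G^*(X_+\wedge S^{-V'})=\pi_{-*}\Gamma(X/\!/G,\Theta(V'))$, compatibly with products.

## 3. Simply connected groups

Let $G$ be compact, simple and simply connected, with maximal torus $T$ of rank $r$ and Weyl group $W$. Let $Y$ be the ordinary scheme underlying $E_T$. It is regular and flat over $\mathbb Z$. For a root $\alpha$, put $D_\alpha=\ker(\alpha:Y\to E)$.

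### 3.1 A finite flat groupoid

The Čech nerve of $\mathbf BT\to\mathbf BG$ has terms $(G/T)^k/\!/T$. By Borel's theorem its colimit is a cover of $\mathbf BG$.

The Bruhat cells filter $\mathcal E_T(G/T_+)$ by even invertible sheaves. So this sheaf is even and locally free of rank $|W|$. Let $X_1\to Y$ be the relative spectrum of its $\pi_0$.

Let $U\subset Y$ be a $W$-invariant affine open. Two homomorphisms $A\to T$ that are conjugate in $G$ are conjugate under $W$. Thus $U$ determines an open of $E_A$ for each $\mathbf BA\to\mathbf BG$ that lifts to $\mathbf BT$, independently of the lift.

Taking sections over these opens turns the Čech nerve into a cosimplicial ring $S_U^\bullet$. By the Künneth formula, $S^k_U$ is the $k$th tensor power of $S^1_U$ over $S_U^0$, and this holds for each choice of vertex. Hence $X_1\rightrightarrows Y$ is a finite flat groupoid. Write $\mathcal X$ for its quotient stack.

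By the projection formula, an object $\mathcal N\in\mathcal Q(\mathbf BG)$ gives cartesian cosimplicial $S_U^\bullet$-modules. Its homotopy groups are therefore sheaves on $\mathcal X$. Using a finite cover by such opens $U$, we obtain a totalization spectral sequence
$$H^s(\mathcal X,\pi_t\mathcal N)\Rightarrow\pi_{t-s}\Gamma(\mathbf BG,\mathcal N).\tag{3}$$
The same construction computes $\mathcal O_B(\mathbf BG)$ from $H^s(\mathcal X,\mathcal O\otimes_{\pi_0R}\pi_tB)$. We use these spectral sequences only when they are concentrated in $s=0$, so they converge.

We describe $X_1$ by the fixed-point method of Goresky–Kottwitz–MacPherson. Restriction to the points $w^{-1}T$ gives a map $\mathcal O_{X_1}\to\prod_W\mathcal O_Y$. It corresponds to a map from the action groupoid $W\times Y$ to $X_1$, and has two properties.

**(a)** It is triangular for the Bruhat filtration, with the Euler classes of the cells on the diagonal. So it is injective, and its determinant has divisor $\frac{|W|}2\sum_{\alpha>0}D_\alpha$.

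**(b)** Every $(f_w)$ in its image satisfies $f_w=f_{ws_\alpha}$ on $D_\alpha$. Indeed, the two fixed points lie on a 2-sphere fixed pointwise by $\ker\alpha\subset T$.

### 3.2 Identifying the stack

Consider the following integral form of Looijenga's theorem [Lo].

**Condition (L).** Over each strict henselization of $\pi_0R$ there are an ample $W$-linearized line bundle $\mathcal L$ on $Y$ and invariant sections $\theta_i\in H^0(\mathcal L^{g_i})$, $0\le i\le r$, such that:

- each $s_\alpha$ acts trivially on the fibres of $\mathcal L$ at the generic points of $D_\alpha$;
- the $\theta_i$ have no common zero;
- the resulting finite map $\widetilde Y\to\mathbb A^{r+1}\setminus0$ has degree $|W|$, where $\widetilde Y$ is the $\mathbb G_m$-torsor of $\mathcal L^{-1}$.

**Proposition 3.1.** Under (L), over each strict henselization, $\mathcal X$ is the weighted projective stack $\mathcal W=\mathbb P(g_0,\dots,g_r)$.

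*Proof.* The map $\widetilde Y\to\mathbb A^{r+1}\setminus0$ is a finite surjection of regular schemes, so it is flat. By normality and the degree condition, it is the quotient by $W$.

Put $X_1'=Y\times_{\mathcal W}Y$. Both $\mathcal O_{X_1}$ and $\mathcal O_{X_1'}$ are locally free subsheaves of $\prod_W\mathcal O_Y$. To prove them equal, it suffices to compare them at each point $y$ of codimension one.

The fixed scheme of $w\in W$ has fibrewise codimension $\mathrm{rank}(w-1)$. The fixed scheme of $s_\alpha$ is $D_\alpha$, because $\alpha^\vee$ is primitive. So if $y$ lies on no $D_\alpha$, its inertia group is trivial, and both sheaves equal $\prod_W\mathcal O_y$.

Otherwise $y$ is a generic point of some $D_\alpha$. This divisor is flat over $\mathbb Z$, so $y$ has characteristic zero and $D_\alpha$ is reduced at $y$. The inertia group is $\{1,s_\alpha\}$. Consider
$$N=\{(f_w): f_w\equiv f_{ws_\alpha}\bmod\mathfrak m_y\}\subset\textstyle\prod_W\mathcal O_y,$$
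which has colength $|W|/2$. By (a) and (b), $\mathcal O_{X_1,y}=N$.

Above $y$, the element $s_\alpha$ acts on $\widetilde Y$ as a reflection. The quotient map is thus étale locally $t\mapsto t^2$. Its self-fibre product consists of the two branches $t'=\pm t$, glued along $t=0$. Hence $\mathcal O_{X_1',y}=N$ as well.

So $X_1=X_1'$. The groupoid structures agree, because they agree on the schematically dense open where both are $W\times Y$. Finally, $Y\to\mathcal W$ is faithfully flat. ∎

**Lemma 3.2.** Condition (L) holds for $SU(n)$, and for $\mathrm{Spin}(2n)$ with $n\ge4$.

*Proof.* For $SU(n)$, use the map $Y=\{\sum x_i=0\}\to|n\cdot0|=\mathbb P^{n-1}$ of degree $n!$, and pull back $\mathcal O(1)$.

For $\mathrm{Spin}(2n)$ we have $Y=\{(x_1,\dots,x_n,s):\sum x_i=2s\}$, which has degree 4 over $E^n$. Take $\mathcal L=\mathcal O(\sum_i\{x_i=0\})$. Its canonical section is invariant and is nonzero at the generic points of each $D_\alpha$. This gives the first requirement.

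*Four sections of $\mathcal L$.* Let $\mathfrak D=\sum_i\{z=x_i\}\subset Y\times E$, and let $\mathcal P$ be the Poincaré bundle. Up to a line bundle from the base,
$$\mathcal O(\mathfrak D-n\cdot0)=\mathcal L\otimes\mathcal P(2s,z)^{\pm1}.$$
Now $\mathcal P(2s,z)=\mathcal P(s,2z)$ is trivial on $Y\times E[2]$. Restricting the canonical section of $\mathcal O(\mathfrak D)$ to $Y\times E[2]$ therefore gives four sections of $\mathcal L$. Their common zero locus $Z$ is the locus where the degree $n$ divisor $\mathfrak D$ contains the degree 4 divisor $E[2]$. Its fibres have dimension $n-4$ in every characteristic.

These sections are invariant. Over the geometric generic point, their span has a basis with the $W$-stable divisors $\sum_i\{x_i=a\}$, for $a\in E[2]$. Each basis vector is thus an eigenvector for $W$. It is generically nonzero on $D_\alpha$, so $s_\alpha$ fixes it.

*Sections of $\mathcal L^2$.* The composite $Y\to E^n\to\mathrm{Sym}^n\mathbb P^1=\mathbb P^n$ is finite, and is given by invariant sections of $\mathcal L^2$. The residue field of the base is infinite, so we can choose $n-3$ hyperplanes whose intersection misses the image of $Z$ in the closed fibre. By properness it misses the image in every fibre.

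We have found sections of weights $(1,1,1,1,2,\dots,2)$ with no common zero. The degree of the resulting map is $(\mathcal L^n)\prod g_i=4\,n!\cdot2^{n-3}=|W|$. ∎

**Proposition 3.3.** Suppose $G$ satisfies (L).

1. $\mathcal O_B(\mathbf BG)\simeq B$ for every $B$.
2. If $\mathcal N\in\mathbf{pic}(\mathbf BG)$ restricts to an even sheaf on $E_T$ with $\pi_0\mathcal N\cong\mathcal O_Y$, then $\mathcal N$ is trivial.

*Proof.* For any module $M$ over the base, $H^*(\mathcal W,\mathcal O\otimes M)$ is $M$, in degree zero. By flat base change the same holds for $\mathcal X$. This proves (1).

For (2), the descent datum on $\mathcal O_Y$ is a unit $(u_w)\in H^0(X_1,\mathcal O)\subset\prod_W\pi_0R$ with $u_1=1$. Each $D_\alpha$ contains the zero section, so (b) forces $u_w=1$ for all $w$. Thus $\pi_0\mathcal N\cong\mathcal O_{\mathcal X}$. By (3), its generator lifts to a global section, which trivializes $\mathcal N$. ∎

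## 4. Acyclic presheaves

Here presheaves may be on $\mathrm{Glo}$ or on its full subcategory of tori. Let $K$ be a spectrum. Call $b$ **$K$-acyclic** if
$$\mathrm{Map}(b,gl_1\mathcal O_B)\simeq *\quad\text{for every $K$-local $E_\infty$-$R$-algebra $B$.}$$
When $K$ is the sphere we say *acyclic*. If $b$ is acyclic, then $\mathrm{Map}(b,\mathbf{pic})$ is discrete.

The functor $B\mapsto\mathrm{Map}(b,gl_1\mathcal O_B)$ is accessible, and it preserves limits because $\Gamma(E_A,\mathcal O)$ is dualizable. So it is corepresented by an augmented $R$-algebra $H(b)$. We have $H(\Sigma b)=R\otimes_{H(b)}R$. The presheaf $b$ is $K$-acyclic exactly when $R\to H(b)$ is a $K$-equivalence.

**Lemma 4.1.**

1. $K$-acyclic presheaves are closed under colimits, retracts, extensions, and tensoring with arbitrary presheaves.
2. A presheaf is acyclic if it is $\mathbb Q$-acyclic and $\mathbb S/p$-acyclic for all $p$. It is $\mathbb S/p$-acyclic if it is $K(1)$- and $K(2)$-acyclic.
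3. Let $M\to M'$ be a map of $E_\infty$-monoids in orbispaces that is an equivalence on $\mathcal O_B$ for all $K$-local $B$. Then the cofibre of $M^{gp}\to M'^{gp}$ is $K$-acyclic.

*Proof.* In (1), only the tensor statement needs proof. It suffices to tensor with the generators $\Sigma^\infty_+\mathbf BA$, and then it follows from formula (1) of §2.2. Part (2) holds because a $p$-local $R$-module is $E(2)$-local. In (3), the same formula shows that each $M^k\to M'^k$ is an equivalence on $\mathcal O_B$. Now apply $(*)$. ∎

We will use part (1) for relative tensor products too, through the bar construction.

By Ravenel–Wilson [RW], the spaces $K(\mathbb Z/p,n+1)$ and $K(\mathbb Z,n+2)$ have the $K(n)$-homology of a point. So by part (3):

- $\Sigma^3\mathbb Z$ is $K(1)$-acyclic;
- $\Sigma^3\mathbb Z/p$ is $K(2)$-acyclic;
- $\Sigma^4\mathbb Z$ and $\Sigma\mathbb Z[1/p]$ are $\mathbb S/p$-acyclic.

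Call a presheaf $c$ *connected* if $\pi_0c$ vanishes at the trivial group. The next lemma says that tensoring with a connected presheaf is as good as suspending.

**Lemma 4.2 (rigidity).** On tori, if $\Sigma b$ is $K$-acyclic and $c$ is connected, then $b\otimes c$ is $K$-acyclic.

*Proof.* There is a map $\bigoplus\Sigma^\infty\mathbf BT_i\to c$ that is surjective on $\pi_0$. Its cofibre is a suspension. Each $\Sigma^\infty\mathbf BT_i$ is a sum of positive tensor powers of $\Sigma^\infty P$. So it suffices to treat $c=\Sigma^\infty P$.

Put $\Gamma_E=\Gamma(E,\mathcal O)$, with augmentation ideal $I$. Its homotopy is exterior over $\pi_*R$ on a class of degree one. The Ext spectral sequence for $\mathrm{map}_{\Gamma_E}(R,\Sigma^{-1}I)$ lies in even total degrees, so it collapses. Hence $I\simeq\Sigma R$ as a $\Gamma_E$-module.

Let $B$ be $K$-local and put $B'=B\otimes_R\Gamma_E$, which is also $K$-local. We obtain a cofibre sequence of $B'$-modules
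$$\Sigma B\to B'\to B.\tag{4}$$

Write $H=H(b)$. We must show that $\mathrm{Map}(H,B')\to\mathrm{Map}(H,B)$ has contractible fibre. Both are discrete groups by hypothesis.

Let $f:H\to B'$ be in the kernel, and form $C=B'\otimes_HR$ using $f$. Then $C\otimes_{B'}B=B\otimes_RH(\Sigma b)$, which is $K$-equivalent to $B$. By (4), the map $B'\to C$ is a $K$-equivalence. So $f$ factors as $H\to R\to L_KC\simeq B'$, and $f$ is the base point. ∎

**Proposition 4.3.** Let $(b,G_n)$ be $(\mathbf{su},SU(4n))$ or $(\mathbf{spin},\mathrm{Spin}(8n))$. Let $v_n:\mathbf BG_n\to\Omega^\infty b$ classify the standard representation minus its dimension.

1. The presheaf $b$ is acyclic.
2. A map $f:b\to\mathbf{pic}$ is null if, for each $n$, the restriction of $f(v_n)$ to a maximal torus is even with trivial $\pi_0$.

*Proof.* We treat $\mathbf{spin}$; the other case is identical. Let $\mathrm{Vect}$ be the monoid of real representations and put $\Pi=\Omega^\infty(\tau_{\le2}ko)^b$. Let $\mathrm{Fin}=\coprod B\Sigma_n$ be the constant monoid of finite sets, and map it to $\mathrm{Vect}$ by $S\mapsto(\mathbb R^8)^S$.

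Put $M=\mathrm{Vect}\times_\Pi\mathrm{Fin}$, with its rank zero part replaced by a point. The map $M\to\mathrm{Fin}$ has a section. Its fibre over a set of size $n\geq 1$ is $\mathbf BG_n$.

We claim that
$$M^{gp}=\mathrm{Vect}^{gp}\times_\Pi\mathrm{Fin}^{gp}=b\oplus\mathbb S.$$
Fix $A$, and form telescopes along a cofinal sequence in $\pi_0M(A)$. Its images in $\mathrm{Fin}$ and $\mathrm{Vect}(A)$ are cofinal, since $8V$ is spin for every $V$. Telescopes commute with the pullback. By the group completion theorem [MS, Ra], the map from each telescope to the group completion has acyclic homotopy fibres. This property is stable under pullback. So the comparison map is a homology equivalence of infinite loop spaces, which proves the claim.

By Proposition 3.3(1), $\mathrm{Fin}\to M$ is an equivalence on every $\mathcal O_B$. Lemma 4.1(3) now proves (1).

The same fact shows that $\mathrm{Map}(\mathrm{Fin}^k,\mathbf{pic}^l)\to\mathrm{Map}(M^k,\mathbf{pic}^l)$ is an inclusion of components. Its image consists of the maps that are constant on each fibre. Under the hypothesis of (2), $f|_M$ is constant on fibres by Proposition 3.3(2). By $(*)$, it factors through $\mathrm{Fin}$ as an $E_\infty$ map. So it vanishes on the summand $b$. ∎

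## 5. The complex case

### 5.1 Reduction to tori

**Lemma 5.1.** The presheaves $\mathbf{ku}$, $\mathbf Z(2)$ and $\mathbf{su}$ are left Kan extended from tori. The left Kan extension $\mathbf Z(4)'$ of the restriction of $\mathbf Z(4)$ to tori is a cover of $\mathbf Z(4)$.

*Proof.* Resolve $\widehat A$ by a simplicial lattice $\Lambda_\bullet$, with dual tori $T^\bullet$. The Kan extension of a presheaf $b$ has value $|b(T^\bullet)|$ at $A$. Indeed, both constructions preserve colimits in $b$, and they agree on representables.

We have $\pi_*\mathbf{ku}(A)=\mathbb Z[\widehat A][\beta]$, where $\beta$ is the Bott class. Also $\mathbf Z(2)(A)$ has $\pi_0=\widehat A$ and $\pi_2=\mathbb Z$. This proves the claim for $\mathbf{ku}$ and $\mathbf Z(2)$. It follows for $\mathbf{su}$, since $\mathbf{ku}/\mathbf{su}$ is an extension of $\mathbb Z$ by $\mathbf Z(2)$.

For $\mathbf Z(4)$, write $A$ as a product of circles and finite cyclic groups $A_i$, and resolve each factor. The Künneth formula splits the comparison map into summands indexed by sets of factors.

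- For no factors, the map is the identity of $\Sigma^4\mathbb Z$.
- For one factor it is an equivalence, since the derived symmetric square of $\mathbb Z/n$ is $\mathbb Z/n$.
- For two factors, both sides are $\widehat A_i\otimes^L\widehat A_j$.
- For three or more factors, the source is zero. The target is zero unless there are exactly three factors, all finite. In that case it is concentrated in $\pi_0$.

So the map is an inclusion of components, and is an equivalence when $A$ is 2-generated. ∎

A functor $\Phi$ from lattices to abelian groups defines a discrete presheaf on tori, by evaluation on character lattices. We write $\Lambda$ for the identity functor. We call $\Phi$ *reduced* if $\Phi(0)=0$.

**Lemma 5.2.** On tori, $\Sigma^2\Lambda$ is $\mathbb S/p$-acyclic.

*Proof.* There is a cofibre sequence $\Sigma^4\mathbb Z\to\Sigma^2\mathbf Z(2)\to\Sigma^2\Lambda$, so it suffices to treat $\Sigma^2\mathbf Z(2)$. This is a retract of $\Sigma^2\mathbb Z\otimes\mathbf Z(2)$, which is $K(1)$-acyclic by Lemma 4.2.

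For $K(2)$ we work on all of $\mathrm{Glo}$, as Lemma 5.1 permits. Let $\mu$ be the fibre of $p$ on $\mathbf Z(2)$, so that $\Omega^\infty\mu=\mathbf BC_p$. Let $Z'\subset\mathbf Z(2)$ be the union of the components in the image of $p$. There is a cofibre sequence
$$\Sigma\mu\to\mathbf Z(2)/p\to\mathbf Z(2)/Z'.$$

The orbispace $\Omega^\infty Z'$ is the colimit of the Čech nerve of $p:P\to P$. By (I1), this nerve corresponds to the Čech nerve of the faithfully flat map $[p]:E\to E$. Flat descent and Lemma 4.1(3) show that $\mathbf Z(2)/Z'$ is acyclic.

The map $\mathcal O_B(C_p)\to B^{BC_p}=\mathcal O_B(S(\infty L)/\!/C_p)$ is completion along the zero section of $E[p]$. Modulo $(p,v_1)$, the scheme $E[p]$ is supported on this section. So the map is an equivalence for $K(2)$-local $B$. By Lemma 4.1(3), the cofibre of $\Sigma\mathbb Z/p\to\mu$ is $K(2)$-acyclic. Hence so is $\Sigma^2\mu$.

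It follows that $\Sigma\mathbf Z(2)/p$ is $K(2)$-acyclic. By extensions and colimits, so is $\Sigma\mathbf Z(2)/p^\infty$. The cofibre sequence
$$\Sigma\mathbf Z(2)/p^\infty\to\Sigma^2\mathbf Z(2)\to\Sigma^2\mathbf Z(2)[1/p]$$
finishes the proof. ∎

**Lemma 5.3.** The following presheaves on tori are $\mathbb S/p$-acyclic:

1. every 4-connective $H\mathbb Z$-module;
2. $\Sigma^3\Phi$, for $\Phi$ reduced;
3. $\Sigma^2\Phi$, for $\Phi$ reduced and polynomial in the sense of Eilenberg–Mac Lane;
4. $\Sigma\Phi$, for $\Phi$ a quotient of $\Lambda^{\otimes d}$ with $d\ge2$;
5. the cokernel of the Koszul map $\wedge^3\Lambda\to\Lambda\otimes\wedge^2\Lambda$.

*Proof.* A module is a retract of its tensor product with $H\mathbb Z$. So (1) follows from the acyclicity of $\Sigma^4\mathbb Z$, and (2) follows from this and Lemma 4.2.

For (3), induct on the degree $d\geq1$. The top cross effect of $\Phi$ is multi-additive, so it has the form $M\otimes\Lambda_1\otimes\dots\otimes\Lambda_d$. The fold map gives $M\otimes\Lambda^{\otimes d}\to\Phi$, with reduced kernel and with cokernel of degree less than $d$. Apply Lemma 5.2 to the source, (2) to the kernel, and induction to the cokernel.

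For (4), $\Sigma\Lambda^{\otimes d}$ is acyclic by Lemmas 5.2 and 4.2. Apply (3) to the kernel of $\Lambda^{\otimes d}\to\Phi$.

For (5), $\Lambda\otimes\wedge^2\Lambda$ is acyclic by (4) and Lemma 4.2. The Koszul map is injective, and $\Sigma\wedge^3\Lambda$ is acyclic by (4). ∎

### 5.2 The cube of the augmentation ideal

From now until §6 we work on tori. Put
$$J_n=\mathrm{fib}\big(\mathbf{ku}\to(\tau_{<2n}ku)^b\big),$$
so that $J_2=\mathbf{su}$. Let $S=\mathbb Z[\Lambda][\beta]=\pi_*\mathbf{ku}(T)$. Let $\mathfrak m\subset S$ be generated by $\beta$ and the elements $\chi-1$ for characters $\chi$.

In $ku^*(BT)$ we have $\chi-1=\beta c_1(\chi)$. It follows that $\pi_*J_n=\mathfrak m^n$ and $J_n/J_{n+1}=\mathbf Z(2n)$. The ring $\mathbf{ku}$ acts on $\mathbf Z(2n)$ through $\mathbf{ku}/J_1=\mathbb Z$. Define the $H\mathbb Z$-module
$$D=\mathrm{fib}\big(J_2\otimes_{\mathbf{ku}}\mathbb Z\to\mathbf Z(4)\big).$$
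There is a cofibre sequence
$$J_2\otimes_{\mathbf{ku}}J_1\to J_3\to D.\tag{5}$$

**Proposition 5.4.** We have $D=\Sigma F$ for an acyclic presheaf $F$.

*Proof.* **Homotopy groups.** The ideal $\mathfrak m$ is generated by a regular sequence. Put $N=\mathfrak m/\mathfrak m^2=\Lambda\oplus\mathbb Z\beta$, so that $\mathrm{Tor}^S_j(\mathbb Z,\mathbb Z)=\wedge^jN$. The connecting maps for $0\to N\to S/\mathfrak m^2\to\mathbb Z\to0$ are the injective Koszul maps. Therefore
$$\mathrm{Tor}_i^S(\mathfrak m^2,\mathbb Z)=\Phi_i(N):=\mathrm{coker}\big(\wedge^{i+2}N\to N\otimes\wedge^{i+1}N\big).$$

Consider the Künneth spectral sequence for $J_2\otimes_{\mathbf{ku}}\mathbb Z$. Its column $i=0$ maps isomorphically to $\pi_*\mathbf Z(4)$. For $i\ge1$, the group $\Phi_i(N)$ vanishes when $\Lambda=0$. Hence every $\pi_nD$ is a reduced polynomial functor, and
$$\pi_0D=0,\qquad\pi_1D=\Phi_1(\Lambda),\qquad\pi_2D=\Phi_2(\Lambda).$$
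Put $F=\Sigma^{-1}D$.

**At a prime.** Apply Lemma 5.3(5), (4), (3), (2) to the Postnikov layers of $F$ in degrees $0,1,2,3$ respectively. Apply Lemma 5.3(1) to $\tau_{\ge4}F$. This shows that $F$ is $\mathbb S/p$-acyclic.

**Rationally.** The symmetric monoidal functor $\mathbf BT\mapsto\Gamma(E_T,\mathcal O)^\vee\otimes\mathbb Q$ extends to a colimit-preserving symmetric monoidal functor $h$ from presheaves to $R_{\mathbb Q}$-modules.

Let $B$ be rational. The kernel of $\pi_0\mathcal O_B(T)\to\pi_0B$ is nilpotent. On connective $E_\infty$-$\mathbb Q$-algebras, the unipotent components of $gl_1$ and the nilpotent components of the additive spectrum are represented by the classical formal groups $\widehat{\mathbb G}_m$ and $\widehat{\mathbb G}_a$. The logarithm identifies these.

A connected presheaf $b$ has no nonzero maps to a constant discrete presheaf. So for such $b$,
$$\mathrm{Map}(b,gl_1\mathcal O_B)\simeq\mathrm{Map}(b,\tau_{\ge0}\mathcal O_B)=\mathrm{Map}_R(h(b),B).$$
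Thus a connected $b$ is $\mathbb Q$-acyclic if and only if $h(b)=0$. For "only if", take $B$ to be the square-zero extension $R_{\mathbb Q}\oplus h(b)$.

By Proposition 4.3 and Lemma 5.1, $J_2$ is acyclic. So $h$ kills $J_2$ and $J_2\otimes_{\mathbf{ku}}\mathbb Z$. The map $L-1:\Sigma^\infty P\to J_1$ is a rational equivalence, because $P(T)=\Lambda\times\mathbb{CP}^\infty$. Hence
$$h(\mathbf Z(2))=h(J_1)=h(\Sigma^\infty P)=\Sigma^{-1}R_{\mathbb Q}.$$
Cup product identifies $\mathbf Z(4)_{\mathbb Q}$ with $\mathrm{Sym}^2\mathbf Z(2)_{\mathbb Q}$. Therefore $h(\mathbf Z(4))=\mathrm{Sym}^2(\Sigma^{-1}R_{\mathbb Q})=0$. So $h(F)=0$, and Lemma 4.1(2) finishes the proof. ∎

**Proposition 5.5.** The presheaf $J_3$ is acyclic, and $\Theta|_{J_3}$ is null.

*Proof.* Both ends of (5) are acyclic, so $J_3$ is acyclic.

The space $\mathrm{Map}(D,\mathbf{pic})=\mathrm{Map}(F,gl_1\mathcal O_R)$ is contractible. So it suffices to show that $\Theta$ vanishes on $J_2\otimes_{\mathbf{ku}}J_1$.

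The module map $\mathbf{ku}\otimes\Sigma^\infty_+P\to J_1$ defined by $L-1$ is surjective on $\pi_0$. Therefore the cofibre of
$$J_2\otimes\Sigma^\infty_+P\to J_2\otimes_{\mathbf{ku}}J_1$$
is again the suspension of an acyclic presheaf. So it suffices to show that $\Theta$ vanishes on $J_2\otimes\Sigma^\infty_+P$.

By Zariski descent on $E$,
$$\mathrm{Map}(J_2\otimes\Sigma_+^\infty P,\mathbf{pic}_R)=\lim_{\mathrm{Spec}R'\subset E}\mathrm{Map}(\mathbf{su},\mathbf{pic}_{R'}).$$
This is a limit of sets, so we may work over one affine open $\mathrm{Spec}\,R'$. The map in question is $V\mapsto\Theta(V\otimes(L-1))$.

We apply Proposition 4.3(2). Let $\chi_i$ be the standard weights of $SU(4n)$. The sheaf $\Theta((\chi_i-1)(L-1))$ is even. Its $\pi_0$ is the normalized Poincaré bundle $\mathcal P(\chi_i,L)$. By the theorem of the cube, $\bigotimes_i\mathcal P(\chi_i,L)=\mathcal P(\prod_i\chi_i,L)$. This is trivial, since $\prod_i\chi_i=1$. ∎

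## 6. Proofs of the main results

### Theorem A(1) and A(2)

By Proposition 5.5, $\Theta:J_2\to\mathbf{pic}$ factors through $J_2/J_3$ on tori. By Lemma 5.1, the factorization extends to a map $\tau:\mathbf Z(4)\to\mathbf{pic}$ on $\mathrm{Glo}$, with $\tau\lambda\simeq\Theta$ on $\mathbf{su}$.

Next apply Proposition 4.3(2) to $\Theta-\tau\lambda$ on $\mathbf{spin}$. On a maximal torus of $\mathrm{Spin}(8n)$, the standard representation is the realification of $\sum\chi_i$. Here $\prod\chi_i=s^2$ for a character $s$. So $v_n$ restricts to the realification of
$$\textstyle\sum_i(\chi_i-1)-s+s^{-1}.$$
This has rank zero and trivial determinant, so it lies in $\mathbf{su}$, where $\Theta-\tau\lambda$ vanishes. Hence $\Theta\simeq\tau\lambda$ on $\mathbf{spin}$, and $\Theta$ is null on $\mathbf{string}$.

We now show that $\mathbf{string}$ is acyclic. Let $J_3'$ be the Kan extension of $J_3$. Let $\mathbf{spin}'=\lambda^{-1}\mathbf Z(4)'$, which is a cover of $\mathbf{spin}$. The maps $J_3'\to\mathbf{su}$ and $\mathbf{string}\to\mathbf{spin}'$ have the same cofibre $\mathbf Z(4)'$. So there is a cofibre sequence
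$$J_3'\to\mathbf{string}\to\mathbf{spin}'/\mathbf{su}.$$
Both ends are acyclic, so $\mathbf{string}$ is acyclic.

The two spaces in A(1) and A(2) are nonempty torsors under $\mathrm{Map}(\mathbf{string},gl_1\mathcal O_R)$. They are therefore contractible for each chart $R$. Their limits over étale charts are contractible as well, which proves the statements for TMF. ∎

### Theorem A(3)

At the trivial group, $\Theta$ is the usual $J$-homomorphism. Its nullhomotopy is an $E_\infty$ orientation $\sigma$ [AHR, §2].

Over a chart, the Thom class of $\prod_{i=1}^3(L_i-1)$ on $(\mathbb{CP}^\infty)^3$ is the completion of a trivialization on $E^3$, normalized at the origin. There is only one such trivialization, namely the canonical cubical structure. So $\sigma$ restricts on $MU\langle6\rangle$ to the orientation of [AHS], whose genus is the Witten genus. The map $MU\langle6\rangle\to\mathrm{MString}$ is rationally surjective, so $\sigma$ refines the Witten genus.

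It remains to lift $\sigma$. The spectrum $\mathrm{tmf}$ is the connective cover of $\mathrm{TMF}\times_{KO((q))}KO[[q]]$ [HL]. So it suffices to show that $\sigma$ agrees in $KO((q))$ with an orientation of [AHR]. Their ratio is a map
$$d:\tau_{\ge8}ko\to g:=\tau_{\ge4}\,gl_1KO((q)).$$
It is rationally zero, because the genera agree. Both spectra have rational homotopy only in degrees divisible by 4. By the arithmetic square, it suffices to show that $d$ vanishes after each $p$-completion.

The $K(1)$-local logarithm gives $g_p^\wedge\simeq\tau_{\ge4}KO((q))^\wedge_p$ [AHR, §4]. The spectrum $KO((q))^\wedge_p$ is a completed free $KO$-module, so it is a retract of a product of copies of $KO^\wedge_p$. Maps $\tau_{\ge8}ko\to KO_p^\wedge$ are detected on rational homotopy [AHR, §§7, 9]. Hence $d=0$. ∎

### Corollary B

The twisted Thom isomorphism follows from formula (2) and Theorem A(1).

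For a virtual string representation, write $V-n=V_1-V_2$ with $V_1$ spin and $V_2$ special unitary. Theorem A trivializes $\Theta(V_2-V_1)$ on $\mathbf BG$. By (I3) and (2), the trivialization is a class in $\mathrm{TMF}_G^0(S^{V-n})$. Multiplication by this class is an equivalence on $H$-fixed points for every closed $H\subset G$, because the class trivializes the sheaf on $\mathbf BH$.

Naturality and multiplicativity hold because the nullhomotopy is one of maps of presheaves of spectra. Compatibility with completion is naturality along the map from the constant orbispace $BG$ to $\mathbf BG$. ∎

### Theorem C

We use one further input, which was not needed for Theorem A. It is Davis's form of the Friedman–Morgan section theorem, valid over any connected regular base [Da]. It provides an ample $W$-linearized line bundle $\mathcal L$ of level one on $Y$, on which reflections act trivially along their fixed loci, such that $\bigoplus_kH^0(Y,\mathcal L^k)^W$ is locally a polynomial ring.

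This gives (L) for every simple simply connected $G$. By [Lo], the degrees $g_i$ are the dual Kac labels, whose sum is $h^\vee$. Proposition 3.3(1) now gives $\mathrm{TMF}^G\simeq\mathrm{TMF}$ for simple $G$. Formula (1) extends this to products.

For characters $\chi,\psi$ with Chern classes $x,y$, we have $\lambda((\chi-1)(\psi-1))=xy$. Therefore
$$\pi_0\tau(xy)=\mathcal P(\chi,\psi).\tag{6}$$
So $\pi_0\tau(kc)$ is a line bundle on $\mathcal W$ whose pullback to $Y$ has level $k$. It is therefore $\mathcal O(k)$.

For $k>-h^\vee$, this sheaf has no higher cohomology. Its sections are free on the monomials of weighted degree $k$, which correspond to the dominant affine weights of level $k$. The spectral sequence (3) finishes the proof. ∎

## 7. Applications

### 7.1 Gauging with discrete torsion

Let $G$ be finite. A class in $\pi_*\mathrm{TMF}^G$ has a value at each complex elliptic curve with a chosen homology basis and each commuting pair $(g,h)$.

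On finite groups our theory is Lurie's tempered cohomology [Lu2, §3.5]. His ambidexterity theorem [Lu2, §7] gives a transfer $\int_G:\mathcal O_R(\mathbf BG)\to R$. It is compatible with base change, and so is defined for TMF. Over $\mathbb C$ it is the sum $\frac1{|G|}\sum_{gh=hg}$.

A class $\delta\in H^2(BG;U(1))=H^3(BG;\mathbb Z)$ is a loop in $\mathrm{Map}(\mathbf BG,\Omega^\infty\mathbf Z(4))$. Applying $\tau$ gives a unit $\epsilon_\delta\in\pi_0\mathrm{TMF}^G$.

**Corollary 7.1.** Let $V$ be an $n$-dimensional string representation of $G$, with Euler class $e(V)\in\pi_{-n}\mathrm{TMF}^G$. Changing the string structure by $\delta$ multiplies $e(V)$ by $\epsilon_\delta$. The class $\int_G\epsilon_\delta\,e(V)\in\pi_{-n}\mathrm{TMF}$ lifts Vafa's sum
$$\frac1{|G|}\sum_{gh=hg}\frac{\delta(g,h)}{\delta(h,g)}\,e(V)(g,h).$$
If $n=24k$, this modular form is $\Delta^{-k}f(j)$, where $f\in\mathbb Z[j]$ and $24/\gcd(24,k)$ divides $f(0)$.

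Here $\delta$ is determined up to a universal inversion, fixed by sign conventions.

*Proof.* The dependence on the string structure follows from $\Theta\simeq\tau\lambda$.

To evaluate $\epsilon_\delta$, naturality reduces us to $G=C_N\times C_N$. The generator of $H^3(BG;\mathbb Z)$ is the difference of the two nullhomotopies of $Nxy$ that come from $Nx=0$ and $Ny=0$.

The bi-additivity of $\tau(xy)$ gives a biextension structure on the bundle (6). It is the canonical one, since both are normalized at the origin. So $\tau$ sends the generator to the ratio of the two trivializations of $\mathcal P^N$ on $E[N]\times E[N]$. This ratio is the Weil pairing. Over $\mathbb C$ it equals $e^{\pm2\pi i(ab'-ba')/N}$, which is Vafa's phase.

The last assertion is the known description of the image of $\pi_{-24k}\mathrm{TMF}$ in modular forms [Ho, Proposition 4.6; BR]. ∎

These sums are the partition functions of gauged free fermions in [BE]. The divisibility is the one that the Stolz–Teichner conjecture predicts for holomorphic conformal field theories [LP].

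**Example.** The virtual $U(1)$-representation $L^2-4L+3$ is string. Its trivialization is the function $-\wp'$, by its divisor and its normalization at the origin. Restricting to $C_2$ gives a string structure on eight copies of the real sign representation.

The Euler class vanishes at $0$, and has value $-2/\wp''(a)$ at a point $a$ of order two. In the coordinate $2\pi iz$, these values are
$$-\vartheta_2^4/\eta^{12},\qquad \vartheta_3^4/\eta^{12},\qquad -\vartheta_4^4/\eta^{12}.$$
Up to an overall sign this is the class of [BE]. So the invariants $c_4/\Delta$ and $j/\Delta^2$ computed there are the images of gauged Euler classes in TMF. This includes the Klein four-group example with its two string structures.

For 24 copies of the sign representation, Jacobi's identities give $\pm24/\Delta$. So the divisibility is sharp for $k=1$.

### 7.2 Rigidity and vanishing

The following refines cases of Liu's rigidity and vanishing theorems [Li] to include torsion.

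**Corollary 7.2.** Let a compact simple simply connected group $G$ act on a closed spin manifold $M^n$. Choose a homotopy $\lambda_G(TM)\simeq kc$, if one exists, and give $M$ the resulting string structure.

- If $k=0$, the equivariant genus of $M$ in $\pi_n\mathrm{TMF}^G$ is the image of $\sigma(M)\in\pi_n\mathrm{TMF}$.
- If $0<k<h^\vee$, then $\sigma(M)=0$ in $\pi_n\mathrm{TMF}$.

*Proof.* Embed $M$ in a complex representation $V$, with normal bundle $\nu$. Apply cohomology with coefficients in $\Theta(V)\otimes\tau(-kc)$ to the collapse map $S^V\to M^\nu$. By (2) and Theorem A, this gives a map
$$\Sigma^n\Gamma(M/\!/G,1)\to\Gamma(\mathbf BG,\tau(-kc)).$$
The image of $1$ is the equivariant genus, and it restricts to $\sigma(M)$ at the trivial group. Now apply Theorem C. ∎

For $SU(2)$ the upper bound is sharp. The group acting on itself by left translation, with its right-invariant framing, has $k=2$. It represents a generator of $\pi_3\mathbb S$, which is nonzero in TMF.

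## References

- [A] M. Ando, *The sigma orientation for analytic circle-equivariant elliptic cohomology*, arXiv:math/0201092.
- [AG] M. Ando, J. Greenlees, *Circle-equivariant classifying spaces and the rational equivariant sigma genus*, arXiv:0705.2687.
- [AHR] M. Ando, M. Hopkins, C. Rezk, *Multiplicative orientations of KO-theory and of the spectrum of topological modular forms*, preprint, 2010.
- [AHS] M. Ando, M. Hopkins, N. Strickland, *Elliptic spectra, the Witten genus and the theorem of the cube*, Invent. Math. 146 (2001).
- [BE] D. Berwick-Evans, *Equivariant elliptic cohomology, gauged sigma models, and discrete torsion*, arXiv, 2014.
- [BET] D. Berwick-Evans, A. Tripathy, *A model for complex analytic equivariant elliptic cohomology from quantum field theory*, arXiv:1805.04146.
- [Bo] A. Borel, *Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes*, Tôhoku Math. J. 13 (1961).
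- [BR] R. Bruner, J. Rognes, *The Adams spectral sequence for topological modular forms*, AMS, 2021.
- [Da] D. Davis, *The elliptic Grothendieck–Springer resolution as a simultaneous log resolution of algebraic stacks*, arXiv:1908.04140.
- [GKMP] S. Gukov, V. Krushkal, L. Meier, D. Pei, *A new approach to (3+1)-dimensional TQFTs via topological modular forms*, arXiv:2509.12402.
- [GLP] D. Gepner, S. Linskens, L. Pol, *Global 2-rings and genuine refinements*, arXiv:2407.05124.
- [GM] D. Gepner, L. Meier, *On equivariant topological modular forms*, arXiv:2004.10254.
- [HL] M. Hill, T. Lawson, *Topological modular forms with level structure*, Invent. Math. 203 (2016).
- [Ho] M. Hopkins, *Algebraic topology and modular forms*, Proc. ICM 2002.
- [Li] K. Liu, *On modular invariance and rigidity theorems*, J. Differential Geom. 41 (1995).
- [LMN] S. Linskens, L. Meier, F. Neugebauer, *Classifying equivariant cohomology theories via spectral algebraic geometry*, arXiv:2612.04143.
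- [Lo] E. Looijenga, *Root systems and elliptic curves*, Invent. Math. 38 (1976).
- [LP] Y.-H. Lin, D. Pei, *Holomorphic CFTs and topological modular forms*, Comm. Math. Phys. 401 (2023).
- [LTY] Y.-H. Lin, A. Tominaga, M. Yamashita, *Genuine $C_n$-equivariant TMF*, arXiv:2510.23602.
- [Lu1] J. Lurie, *A survey of elliptic cohomology*, Abel Symp. 4 (2009).
- [Lu2] J. Lurie, *Elliptic cohomology III: Tempered cohomology*, preprint, 2019.
- [LY] Y.-H. Lin, M. Yamashita, *Topological elliptic genera I: The mathematical foundation*, arXiv:2412.02298.
- [MS] D. McDuff, G. Segal, *Homology fibrations and the "group-completion" theorem*, Invent. Math. 31 (1976).
- [Ra] O. Randal-Williams, *"Group-completion", local coefficient systems and perfection*, Q. J. Math. 64 (2013).
- [RW] D. Ravenel, W. S. Wilson, *The Morava K-theories of Eilenberg–MacLane spaces and the Conner–Floyd conjecture*, Amer. J. Math. 102 (1980).
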